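\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Critical Extended Harper Model]{Pure Point Spectrum in the Critical Extended Harper Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the extended Harper operator
\begin{gather*}
 (Hu)_k=c(x_k+\tfrac\alpha2)\,u_{k+1}
 +\overline{c(x_k-\tfrac\alpha2)}\,u_{k-1}+2\cos x_k\;u_k,\\
 c(x)=\lambda_1e^{-ix}+\lambda_2+\lambda_3e^{ix},\qquad x_k=\theta+k\alpha,
\end{gather*}
with \(\alpha/2\pi\) irrational, can have a complete set of eigenvectors although its Lyapunov exponent is zero and none of its hopping coefficients vanishes. Let \(\lambda_1=\lambda_3=-1/(2\cos\gamma)>0\), let \(2\theta\in\alpha\Z+2\pi\Z\), and suppose that
\begin{equation*}
 \sup_{m\geq1}\left|\frac{\sin m\gamma}{m\sin(m\alpha/2)}\right|=\infty .
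\end{equation*}
Then this happens for uncountably many \(\lambda_2\) in every subinterval of \((0,2\lambda_1)\). The condition holds for almost every \(\gamma\) unless \(\alpha/2\pi\) is badly approximable. We also prove that in the rest of the zero exponent regime, outside the wedge \(\lambda_1=\lambda_3\geq\frac12\max(1,\lambda_2)\), there are no eigenvalues at any phase. In particular, the operator of the triangular lattice has purely singular continuous spectrum for all irrational frequencies and all phases.
\end{abstract}
\maketitle

\section{Exceptional Phases}
Fix real numbers \(\alpha\) and \(\theta\), with \(\alpha/2\pi\) irrational, and put \(x_k=\theta+k\alpha\). The extended Harper operator, introduced by Thouless~\cite{t}, acts on \(\ell^2(\Z)\) by
\begin{equation*}
 (Hu)_k=c(x_k+\tfrac\alpha2)\,u_{k+1}
 +\overline{c(x_k-\tfrac\alpha2)}\,u_{k-1}+2\cos x_k\;u_k,
\end{equation*}
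where \(c(x)=\lambda_1e^{-ix}+\lambda_2+\lambda_3e^{ix}\). The couplings are real, with \(\lambda_2\geq0\) and \(s=\lambda_1+\lambda_3\geq0\). The triple \((0,1,0)\) gives the critical almost Mathieu operator, and \((0,1,1)\) describes the triangular lattice in a magnetic field. We work throughout in the regime
\begin{equation}\label{zero}
 \max(s,\lambda_2)\geq1,
\end{equation}
where, by a theorem of Jitomirskaya and Marx~\cite{jm}, the Lyapunov exponent vanishes on the spectrum.

Suppose that \(Hu=Eu\) for some nonzero \(u\in\ell^2(\Z)\). As in Avila, Jitomirskaya and Marx~\cite{ajm}, we pass to the square integrable function \(f(y)=\sum u_ke^{iky}\). It satisfies
\begin{equation*}
 e^{i\theta}d(y)f(y+\alpha)+e^{-i\theta}\,\overline{d(y-\alpha)}f(y-\alpha)
 +2\lambda_2\cos y\;f(y)=Ef(y),
\end{equation*}
where
\begin{equation*}
 d(y)=\lambda_3e^{-i(y+\alpha/2)}+1+\lambda_1e^{i(y+\alpha/2)}.
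\end{equation*}
Here and below, identities between functions of \(y\) hold almost everywhere. Since \(d(-y-\alpha)=\overline{d(y)}\), the function \(f(-y)\) solves the same equation with \(-\theta\) in place of \(\theta\). In terms of
\begin{gather*}
 F(y)=\begin{pmatrix}f(y)\\e^{i\theta}d(y)f(y+\alpha)\end{pmatrix},\qquad
 G(y)=\begin{pmatrix}f(-y)\\e^{-i\theta}d(y)f(-y-\alpha)\end{pmatrix},\\
 R(y)=\begin{pmatrix}0&1\\-|d(y)|^2&E-2\lambda_2\cos(y+\alpha)\end{pmatrix},
\end{gather*}
the two equations read
\begin{equation}\label{dual}
 F(y+\alpha)=\frac{e^{-i\theta}}{d(y)}R(y)F(y),\qquad
 G(y+\alpha)=\frac{e^{i\theta}}{d(y)}R(y)G(y).
\end{equation}
The matrix \(R\) is real, and its determinant \(|d|^2\) has finitely many zeros. Hence, by ergodicity of the rotation, \(F\) and \(G\) are nonzero almost everywhere. Moreover, \(Z=\det(F,G)\) satisfies
\begin{equation}\label{wr}
 Z(y+\alpha)=h(y)Z(y),\qquad h=\overline d/d.
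\end{equation}

Consider first the \emph{wedge}
\begin{equation}\label{wedge}
 \lambda_1=\lambda_3\geq\tfrac12\max(1,\lambda_2).
\end{equation}
There \(d\) is real, so \(Z\) is constant. Also \(d\) has a zero, so \(1/d\) is not integrable, whereas \(Z/d\) is a sum of products of square integrable functions. Therefore \(Z=0\) and \(G=\rho F\), where \(\rho\neq0\) and \(\rho(y+\alpha)=e^{2i\theta}\rho(y)\). The measurable eigenfunctions of the rotation are multiples of characters. Thus \(\rho=Ce^{-iry}\) with an integer \(r\), which means that
\begin{equation}\label{exc}
 2\theta+r\alpha\in2\pi\Z
\end{equation}
and
\begin{equation}\label{parity}
 u_{r-k}=Cu_k\quad\text{for all }k,\qquad C\neq0.
\end{equation}

We call \(\theta\) \emph{exceptional} if \eqref{exc} holds for some \(r\in\Z\); the usual term is \(\alpha\)-rational. The argument just given is due to Han~\cite{h}. It sharpens the main theorem of~\cite{ajm}, and together the two papers exclude eigenvalues at all other phases in the whole self-dual part of \eqref{zero}.

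The exceptional phases were left open there, and to our knowledge two things are known about them. For the critical almost Mathieu operator they carry no eigenvalues, as conjectured in~\cite{ajm} and proved by Jitomirskaya~\cite{j}. In the wedge, on the other hand, two hopping coefficients may vanish and cut a finite matrix out of \(H\), which yields finitely many eigenvalues~\cite{ajm}. The question is whether such a splitting is the only source of eigenvalues in \eqref{zero}. We will prove that outside the wedge there are no eigenvalues at all, and that inside it the answer is negative: the spectrum may be pure point without any splitting.

\section{Winding Number}
Assume for the moment that \(s\geq1\) and \(\lambda_1\neq\lambda_3\). With \(z=e^{i(y+\alpha/2)}\) we have
\begin{equation*}
 d=1+s\re z+i(\lambda_1-\lambda_3)\im z.
\end{equation*}
For \(s>1\) this is an ellipse surrounding the origin, so \(h\) has winding number \(\pm2\). For \(s=1\) we have
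\begin{equation*}
 d=(1+z)(\lambda_1+\lambda_3z^{-1}),\qquad
 h=\frac{\lambda_1+\lambda_3z}{\lambda_3+\lambda_1z},
\end{equation*}
and the winding number is \(\pm1\), because \(\lambda_1^2\neq\lambda_3^2\). In both cases \(h\) is a smooth unimodular function with nonzero winding number.

For such an \(h\) and any constant \(\zeta\) with \(|\zeta|=1\), the equation
\begin{equation}\label{coh}
 g(y+\alpha)=\zeta h(y)g(y)
\end{equation}
has no nonzero measurable solution. This is classical (see Furstenberg~\cite{f}), and we recall a proof. The modulus of \(g\) is constant, say \(1\), so that
\begin{equation*}
 h_n(y):=\zeta^n\prod_{j=0}^{n-1}h(y+j\alpha)=g(y+n\alpha)\overline{g(y)}.
\end{equation*}
Hence \(\int_0^{2\pi}h_n\to2\pi\) along any sequence of \(n\) with \(n\alpha\to0\) modulo \(2\pi\). On the other hand, \(h_n'=in\varphi_nh_n\), where \(\varphi_n\) is the \(n\)-th ergodic average of \(h'/ih\). These averages converge uniformly to the winding number, and \(\int_0^{2\pi}\varphi_nh_n=0\). So \(\int_0^{2\pi}h_n\to0\), a contradiction.

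We use this fact twice. First, \eqref{wr} gives \(Z=0\), so again \(G=\rho F\). Now consider the currents
\begin{equation*}
 j_F=\im(\overline{F_1}F_2),\qquad j_G=\im(\overline{G_1}G_2).
\end{equation*}
They are invariant under the rotation by \eqref{dual}, and hence constant. The definitions of \(F\) and \(G\) give \(j_G(y)=-j_F(-y-\alpha)\), while \(G=\rho F\) gives \(j_G=|\rho|^2j_F\). Consequently \(j_F=0\), that is, \(F(y)\) is a complex multiple of a real vector. Then the function
\begin{equation*}
 g=\frac{F_1^2+F_2^2}{|F_1|^2+|F_2|^2}
\end{equation*}
has modulus \(1\). Since \(R\) is real, it satisfies \eqref{coh} with \(\zeta=e^{-2i\theta}\). This is impossible, so the eigenvector \(u\) does not exist. Nothing was assumed about \(\theta\) or \(\lambda_2\).

Outside the wedge, the only couplings in \eqref{zero} not yet covered have \(\lambda_2>s\) and \(\lambda_2\geq1\). For these we change the gauge. Writing \(p=\lambda_1\lambda_3\), we have
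\begin{equation*}
 |c(x)|^2=s^2+\lambda_2^2+2s\lambda_2\cos x+2p(\cos2x-1),
\end{equation*}
which is symmetric in \(s\) and \(\lambda_2\). As \(\lambda_2^2>s^2\geq4p\), there are real numbers \(\kappa_1\neq\kappa_3\) with sum \(\lambda_2\) and product \(p\). The triples \((\lambda_1,\lambda_2,\lambda_3)\) and \((\kappa_1,s,\kappa_3)\) then give Jacobi matrices with the same diagonal and the same moduli of the off-diagonal entries. Such matrices are conjugate by a diagonal unitary, and the second triple belongs to the case already treated. (For \((0,1,0)\) this step is a form of the chiral gauge of~\cite{bjk1}, on which~\cite{j} is based. See \cite{hj,bjk2} for related work on the extended model.) We conclude:

\medskip\noindent\textbf{(A)} \emph{If the couplings satisfy \eqref{zero} but not \eqref{wedge}, then \(H\) has no eigenvalues, for any irrational \(\alpha/2\pi\) and any \(\theta\).}\medskip

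A bounded Jacobi matrix has no absolutely continuous spectrum if its off-diagonal entries tend to zero along a subsequence in each direction~\cite{d}. This applies whenever \(c\) has a real zero, and so in particular when \(\lambda_2=s\). Thus for \(\lambda_2=s\geq1\) and \(\lambda_1\neq\lambda_3\), which includes the triangular lattice, the spectrum is purely singular continuous at every phase.

\section{Gr\"unbaum's Matrix}
From now on the couplings lie in the wedge and \(\theta\) satisfies \eqref{exc}. Write
\begin{equation*}
 \lambda_1=\lambda_3=-\frac1{2\cos\gamma},\qquad\lambda_2=-2\lambda_1t,
\end{equation*}
with \(\pi/2<\gamma\leq\pi\). Then \(H=2\lambda_1J_t\), where
\begin{gather*}
 (J_tu)_k=b_ku_{k+1}+b_{k-1}u_{k-1}+v_ku_k,\\
 b_k=\cos(x_k+\tfrac\alpha2)-t,\qquad v_k=-2\cos\gamma\cos x_k.
\end{gather*}
We keep \(\alpha\), \(\theta\) and \(\gamma\) fixed and let \(t\) range over \([-1,1]\); the wedge corresponds to \(t\leq0\). Note that \(\|J_t\|\leq6\) and \(\|J_t-J_{t'}\|\leq2|t-t'|\).

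For every integer \(n\geq r/2\) put
\begin{equation*}
 I_n=\{r-n,\ldots,n\},\qquad t_n=\cos(x_n+\tfrac\alpha2).
\end{equation*}
By \eqref{exc} and the irrationality of \(\alpha/2\pi\), we have \(\cos(x_k+\alpha/2)=t_n\) exactly for \(k=n\) and \(k=r-n-1\). So the numbers \(t_n\) are pairwise distinct, and they are clearly dense in \([-1,1]\). Moreover, \(J_{t_n}\) leaves \(\ell^2(I_n)\) invariant. Its restriction \(J^{(n)}\) to this space is a finite Jacobi matrix with nonzero off-diagonal entries, and therefore has simple spectrum.

These blocks are the splittings mentioned in Section~1. By \eqref{parity}, the two remaining half-lines carry no eigenvectors, so the spectrum of \(J_{t_n}\) is continuous on the whole orthogonal complement of \(\ell^2(I_n)\). We have to move \(t\) away from \(t_n\) without losing the eigenvectors of the block to this continuous spectrum.

The tool for this is the real symmetric Toeplitz matrix \(S_{kl}=S(k-l)\), where
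\begin{equation*}
 S(m)=\frac{\sin m\gamma}{\sin(m\alpha/2)}\quad(m\neq0),\qquad S(0)=0.
\end{equation*}
It need not define a bounded operator, but its products with a tridiagonal matrix make sense entry by entry. With \(m=k-l\),
\begin{equation*}
 (J_tS-SJ_t)_{kl}=(b_k-b_{l-1})S(m+1)+(b_{k-1}-b_l)S(m-1)+(v_k-v_l)S(m),
\end{equation*}
and with \(\sigma=(x_k+x_l)/2\),
\begin{align*}
 b_k-b_{l-1}&=-2\sin\sigma\,\sin\tfrac{(m+1)\alpha}2,\\
 b_{k-1}-b_l&=-2\sin\sigma\,\sin\tfrac{(m-1)\alpha}2,\\
 v_k-v_l&=4\cos\gamma\,\sin\sigma\,\sin\tfrac{m\alpha}2.
\end{align*}
Since \(S(m)\sin(m\alpha/2)=\sin m\gamma\) for all \(m\), including \(m=0\), we get
\begin{equation*}
 (J_tS-SJ_t)_{kl}=-2\sin\sigma\,
 \bigl(\sin(m+1)\gamma+\sin(m-1)\gamma-2\cos\gamma\sin m\gamma\bigr)=0.
\end{equation*}
For \(t=t_n\) the matrix \(J_t\) is block diagonal. Hence, denoting by \(S^{(n)}\) the submatrix of \(S\) with rows and columns in \(I_n\), we obtain
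\begin{equation}\label{comm}
 J^{(n)}S^{(n)}=S^{(n)}J^{(n)}.
\end{equation}

This commuting pair was found by Gr\"unbaum~\cite{g1,g2} in the theory of discrete prolate spheroidal sequences. There the tridiagonal matrix serves to diagonalize the Toeplitz one. We use the pair in the opposite direction: a small denominator opens a wide gap in the spectrum of the Toeplitz matrix, and this gap controls eigenvectors of the tridiagonal one, whatever the spacing of its eigenvalues may be.

\section{Enlarging a Block}
Suppose from here on that
\begin{equation}\label{cond}
 \sup_{Q\geq1}\frac{|S(Q)|}Q=\infty.
\end{equation}
Write \(Q\alpha=2\pi P+\varepsilon\) with \(P\in\Z\) and \(|\varepsilon|\leq\pi\). If \(P\) and \(Q\) have a common divisor \(a\), then
\begin{equation*}
 |\sin Q\gamma|\leq a\,|\sin(Q\gamma/a)|,\qquad
 |\sin(\varepsilon/2)|\geq|\sin(\varepsilon/2a)|,
\end{equation*}
so replacing \(Q\) by \(Q/a\) does not decrease \(|S(Q)|/Q\). We may therefore fix a sequence of \(Q\to\infty\) along which \(P\) and \(Q\) are coprime and \(Q/S(Q)\to0\). Along it
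\begin{equation*}
 Q|\varepsilon|\leq\pi Q|\sin(\varepsilon/2)|\leq\frac{\pi Q}{|S(Q)|}\to0.
\end{equation*}
All limits in this section are taken along this sequence.

Fix \(n\). Take \(Q\) so large that \(Q>|I_n|\) and \(Q|\varepsilon|\leq1\), and put
\begin{equation*}
 n'=Q+r-n-1.
\end{equation*}
By \eqref{exc} we have \(t_{n'}=\cos(x_n+\alpha/2-\varepsilon)\), so \(t_{n'}\to t_n\). The set \(I_{n'}\) has fewer than \(2Q\) elements. It consists of \(I_n\) and two wings,
\begin{equation*}
 L=\{n+1-Q,\ldots,r-n-1\},\qquad L+Q=\{n+1,\ldots,n'\}.
\end{equation*}
The reason for this choice of \(n'\) is that \(k\) and \(k+Q\) both belong to \(I_{n'}\) exactly when \(k\in L\). Thus the large entries \(S(\pm Q)\) of \(S^{(n')}\) join the wings to each other and do not touch \(I_n\). In other words,
\begin{equation}\label{split}
 S^{(n')}=S(Q)\,W+T,
\end{equation}
where \(W\) interchanges the basis vectors \(\delta_k\) and \(\delta_{k+Q}\) for \(k\in L\) and vanishes on \(\ell^2(I_n)\), and
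\begin{equation*}
 T_{kl}=\begin{cases}S(k-l)&\text{if \(Q\nmid k-l\),}\\
 0&\text{if \(Q\mid k-l\).}\end{cases}
\end{equation*}
The eigenvalues of \(W\) are \(0\) and \(\pm1\), and its kernel is precisely \(\ell^2(I_n)\).

To estimate \(T\), let \(K\) and \(K^0\) be the matrices on \(I_{n'}\) with entries
\begin{equation*}
 K_{kl}=\frac1{\sin(m\alpha/2)},\qquad
 K^0_{kl}=\frac1{\sin(\pi mP/Q)},\qquad m=k-l,
\end{equation*}
for \(Q\nmid m\), and zero for \(Q\mid m\). Multiplying the entries of a matrix by \(e^{\pm i(k-l)\gamma}\) amounts to a unitary conjugation. Hence \(\|T\|\leq\|K\|\).

If \(mP\equiv\pm j\pmod Q\) with \(1\leq j\leq Q/2\), then \(|\sin(\pi mP/Q)|\geq2j/Q\). Since \(|m|<2Q\), the arguments of the two sines differ by at most \(|\varepsilon|\leq1/Q\). Therefore \(|\sin(m\alpha/2)|\geq j/Q\) and
\begin{equation*}
 |K_{kl}-K^0_{kl}|\leq\frac{|\varepsilon|Q^2}{2j^2}\leq\frac Q{2j^2}.
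\end{equation*}
Each \(j\) occurs at most four times in any row or column, so Schur's test gives
\begin{equation*}
 \|K-K^0\|\leq2Q\sum_{j\geq1}j^{-2}<4Q.
\end{equation*}
As for \(K^0\), put \(\omega=e^{2\pi iP/Q}\). The sum \(\sum_{j=0}^{Q-1}(j-\frac{Q-1}2)\omega^{jm}\) equals \(Q/(\omega^m-1)\) if \(Q\nmid m\), and zero otherwise. Hence for all \(k\) and \(l\)
\begin{equation*}
 e^{-\pi i(k-l)P/Q}K^0_{kl}
 =\frac{2i}Q\sum_{j=0}^{Q-1}\Bigl(j-\frac{Q-1}2\Bigr)\omega^{jk}\omega^{-jl}.
\end{equation*}
On any \(2Q\) consecutive integers, the vectors \((\omega^{jk})_k\), \(0\leq j<Q\), are orthogonal and have squared norm \(2Q\). There the right hand side is a matrix of norm \(2(Q-1)\), and passing to a submatrix gives \(\|K^0\|\leq2Q\). Altogether,
\begin{equation*}
 \|T\|\leq6Q.
\end{equation*}

By \eqref{split}, the symmetric matrix \(S^{(n')}/S(Q)\) thus differs from \(W\) in norm by at most \(\eta=6Q/|S(Q)|\), and \(\eta\to0\). Let \(\Pi\) be its spectral projection for the interval \((-\frac12,\frac12)\). The corresponding projection of \(W\) is the orthogonal projection \(\Pi_0\) onto \(\ell^2(I_n)\). For \(\eta\leq\frac14\), the resolvents of the two matrices on the circle \(|z|=\frac12\) have norms at most \(4\) and \(2\). Integrating their difference over this circle, we find
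\begin{equation*}
 \|\Pi-\Pi_0\|\leq4\eta.
\end{equation*}

Extend both projections by zero to \(\ell^2(\Z)\). By \eqref{comm}, \(\Pi\) commutes with \(J_{t_{n'}}\). So the operators
\begin{equation*}
 B=(J_{t_n}-7)\Pi_0,\qquad B'=(J_{t_{n'}}-7)\Pi
\end{equation*}
are self-adjoint, the first does not depend on \(Q\), and \(\|B'-B\|\to0\). If \(u\) is a unit eigenvector of \(J^{(n)}\) with eigenvalue \(E\), then \(E-7\) is a nonzero, simple and isolated eigenvalue of \(B\). Consequently, for large \(Q\), the operator \(B'\) has a unit eigenvector \(u'\) with nonzero eigenvalue such that \(u'\to u\). This vector lies in the range of \(\Pi\), and is therefore an eigenvector of \(J^{(n')}\). Since \(J^{(n)}\) has only finitely many eigenvalues, we have proved:

\medskip\noindent\textbf{(B)} \emph{Assume \eqref{cond}. For every \(n\geq r/2\) and every \(\tau>0\) there are infinitely many \(n'>n\) such that \(|t_{n'}-t_n|<\tau\) and every unit eigenvector of \(J^{(n)}\) lies within \(\tau\) of a unit eigenvector of \(J^{(n')}\).}\medskip

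\section{Complete Set of Eigenvectors}
It remains to iterate (B). Let \(n_0<n_1<\ldots\) be a sequence such that \(t_{n_j}\) converges to some \(t\), and such that every unit eigenvector of \(J^{(n_j)}\) lies within
\begin{equation*}
 \tau_j=2^{-j}/|I_{n_j}|
\end{equation*}
of a unit eigenvector of \(J^{(n_{j+1})}\). Starting from a unit eigenvector \(u\) of \(J^{(n_j)}\) and passing from each stage to the next, we obtain a Cauchy sequence of unit vectors \(u^{(i)}\), \(i\geq j\). Its limit \(\hat u\) satisfies
\begin{equation*}
 \|\hat u-u\|\leq\sum_{i\geq j}\tau_i\leq2^{1-j}/|I_{n_j}|.
\end{equation*}
Each \(u^{(i)}\) is an eigenvector of \(J_{t_{n_i}}\), and \(J_{t_{n_i}}\to J_t\) in norm. Hence the eigenvalues converge as well, and \(\hat u\) is an eigenvector of \(J_t\).

Now take any basis vector \(\delta_k\). For large \(j\) it belongs to \(\ell^2(I_{n_j})\), so it is a combination of \(|I_{n_j}|\) orthonormal eigenvectors \(u\) of \(J^{(n_j)}\), with coefficients of modulus at most \(1\). Replacing every \(u\) by \(\hat u\) changes this combination by at most \(2^{1-j}\). Letting \(j\to\infty\), we see that \(\delta_k\) lies in the closed span of the eigenvectors of \(J_t\). Thus \(J_t\) has pure point spectrum.

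Such limits \(t\) exist in every open interval \(\Delta\subset(-1,1)\). Choose \(n_0\) with \(t_{n_0}\in\Delta\), and attach \(\Delta\) to it. Suppose that at stage \(j\) we have an index \(n\) and an open interval containing \(t_n\). By (B), there are two indices \(n',n''>n\) with the required approximation property for which \(t_{n'}\) and \(t_{n''}\) lie in this interval. These two points are distinct. Attach to them open intervals of length at most \(2^{-j}\) whose closures are disjoint and lie in the previous interval. In the resulting binary tree every infinite branch gives a sequence as above, and different branches give different limits in \(\Delta\). Only countably many values of \(t\) make some \(b_k\) vanish, and we discard those.

Finally, condition \eqref{cond} is typical. If \(\alpha/2\pi\) is not badly approximable, there are integers \(Q_i\to\infty\) with \(Q_i\sin(Q_i\alpha/2)\to0\). Then \eqref{cond} holds outside the set \(X\) of those \(\gamma\in(\pi/2,\pi]\) for which \(\sin Q_i\gamma\to0\). The integrals \(\int_X\sin^2Q_i\gamma\,d\gamma\) tend to \(0\) by dominated convergence, and to \(|X|/2\) by the Riemann--Lebesgue lemma. So \(X\) has measure zero. Returning to the original couplings, we arrive at the main result.

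\medskip\noindent\textbf{(C)} \emph{Let \(\alpha/2\pi\) be irrational, let \(2\theta\in\alpha\Z+2\pi\Z\), and let \(\lambda_1=\lambda_3=-1/(2\cos\gamma)\) with \(\pi/2<\gamma<\pi\). Suppose that}
\begin{equation*}
 \sup_{m\geq1}\left|\frac{\sin m\gamma}{m\sin(m\alpha/2)}\right|=\infty,
\end{equation*}
\emph{which holds for almost every \(\gamma\) whenever \(\alpha/2\pi\) is not badly approximable. Then every subinterval of \((0,2\lambda_1)\) contains uncountably many \(\lambda_2\) for which no hopping coefficient of \(H\) vanishes and \(\ell^2(\Z)\) has an orthonormal basis of eigenvectors of \(H\).}\medskip

The badly approximable numbers have measure zero, so (C) covers almost every frequency. For an explicit instance, take \(\lambda_1=\lambda_3=1\), that is \(\gamma=2\pi/3\), and \(\alpha/2\pi=\sum_{j\geq1}2^{-3^j}\). The condition is then verified on \(m=2^{3^j}\).

Since the hopping never vanishes, none of the eigenvectors in (C) has finite support. The operators in (C) have zero Lyapunov exponent. By Section~1 and~\cite{d}, the same couplings give purely singular continuous spectrum at every phase which is not exceptional. So the exceptional phases cannot be removed from the theorems of \cite{ajm,h} even if all splittings are excluded, and at those phases the continuous spectrum can disappear entirely. By (A), this can occur only in the wedge.

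We have not listed all the couplings in the wedge for which eigenvalues exist. In particular, \eqref{cond} fails for every \(\gamma\) when \(\alpha/2\pi\) is badly approximable. We expect that for such frequencies the finite blocks are the only source of eigenvalues, but we have no proof of this.

\end{document}
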